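\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\EX}{\mathrm{EX}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\mix}[1]{t_{\mathrm{mix}}^{#1}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The exclusion process mixes fast because of a three-site identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hermon and Pymar bounded the mixing time of the exclusion process on an
$n$-vertex regular graph by $O((\rel+r_*)\log(n/\eps))$, where $\rel$ is the
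relaxation-time of one walk and $r_*$ is a heat-kernel correction. Alon recently
removed both the correction and the regularity assumption, by way of the octopus
inequality. We give an elementary and self-contained proof of the bound
$288\,\rel\log(n/\eps)$, for all graphs and rates. It has three ingredients:

(1) among any three sites, two have the same occupancy;

(2) one square root of the graph Laplacian, shifted by a fraction of its gap;

(3) the eigenvalues of the process on the complete graph.

\noindent
As an application, using also Liggett's correlation inequality, we obtain
Oliveira's conjectured comparison with $k$ independent particles, for all $k$
and all $\eps\le 1/4$.
\end{abstract}

\paragraph*{Keywords:} Exclusion process, mixing time, Dirichlet form, sum of squares.

\section{Introduction}

Let $G=(V,E)$ be a connected graph with $n\ge2$ vertices and rates $r_e>0$ on its
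edges. The \emph{symmetric exclusion process} $\EX(k)$, for $1\le k\le n-1$, is
the Markov process $(A_t)_{t\ge0}$ on $k$-element subsets of $V$ in which the
contents of the two ends of each edge $e$ are exchanged at rate $r_e$. We write
$\RW(k)$ for $k$ independent random walks with the same rates. The heat-kernel of
one walk is $P_t$, its spectral-gap is $\lambda$, and $\rel:=1/\lambda$. The
worst-case total-variation $\eps$-mixing time of a process $Q$ is $\mix{Q}(\eps)$.

Morris \cite{Morris} found the order of the mixing time on discrete tori by
introducing the chameleon process. Oliveira \cite{Oliveira} extended that method
to all graphs, obtaining the bound $C\,\mix{\RW(1)}(1/4)\log(n/\eps)$, and asked
whether
\begin{equation}\label{e:conj}
\mix{\EX(k)}(\eps)\le C\,\mix{\RW(k)}(\eps)
\end{equation}
for a universal constant $C$. The main theorem of Hermon and Pymar
\cite[Theorem 1.1]{HP}, also proved with the chameleon process, gives universal
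constants $C,c>0$ such that on $d$-regular graphs with $r_e\equiv1/d$,
\begin{equation}\label{e:HP}
\forall\eps\in(0,1),\qquad
\max_k\mix{\EX(k)}(\eps)\le C(\rel+r_*)\log(n/\eps).
\end{equation}
Here $r_*:=\inf\{t\ge0:\max_vP_t(v,v)-1/n\le c/(\log n)^2\}$. They deduce that
the left side is at most of order
$\mix{\RW(\lceil\sqrt n\rceil)}(\eps)+r_*\log(n/\eps)$.

The purpose of this paper is to give a short proof of their theorem, using only
linear algebra. Taking complements identifies $\EX(k)$ with $\EX(n-k)$, so in all
proofs we take $k\le n/2$.

\subsection{Our main results}

\begin{theorem}[General mixing bound]\label{t:main}
For every connected $n$-vertex graph and all rates,
\begin{equation}\label{e:main}
\forall\eps\in(0,1),\qquad \max_k\mix{\EX(k)}(\eps)\le 288\,\rel\log(n/\eps).
\end{equation}
In particular,
$\max_k\mix{\EX(k)}(\eps)\le 4032\,\mix{\RW(\lceil\sqrt n\rceil)}(\eps)$
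whenever $\eps\le\max\{1/4,\,1-8n^{-1/4}\}$.
\end{theorem}

Since $r_*\ge0$, inequality \eqref{e:main} contains \eqref{e:HP}. It also contains
the bound for graphs of high degree in \cite[Theorem 1.3]{HP}. The second
assertion covers every fixed $\eps\in(0,1)$ once $n$ is large. It needs some
restriction on $\eps$, because $\mix{\RW(m)}(\eps)=0$ for $\eps\ge1-n^{-m}$.

With one classical correlation inequality added, the method gives a bound that
depends on $k$.

\begin{theorem}[Mixing for a given number of particles]\label{t:few}
For every connected graph, all rates, all $k$ and all $\eps\in(0,1)$,
\begin{equation}\label{e:few}
\mix{\EX(k)}(\eps)\le\mix{\RW(1)}\!\left(\tfrac{\eps}{4k}\right)
+144\,\rel\log(8k/\eps^2).
\end{equation}
In particular, \eqref{e:conj} holds with a universal constant for all $k$ and all
$\eps\le1/4$.
\end{theorem}

This implies the spectral-profile bound of \cite[Theorem 1.2]{HP}; see
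Remark~\ref{r:sp}. To our knowledge, \eqref{e:conj} was previously known only
under conditions on $k$ or on the graph \cite{Alon,HP,HP2}. The proof of
Theorem~\ref{t:main} does not use Theorem~\ref{t:few}.

\subsection{Earlier proofs and sources of the ideas}

The order of the bound \eqref{e:main} is not new. For $\eps=1/4$ it is
Theorem~1.10 of Alon \cite{Alon}, whose proof is the closest earlier one and the
simplest we know of. That proof starts from the octopus inequality of Caputo,
Liggett and Richthammer \cite{CLR}, the hard step in the resolution of Aldous'
spectral-gap conjecture. Iterating this inequality and passing to a limit
compares $G$ with the graph whose weights are $P_t(x,y)$. This step is due to
Hermon, Kozma and Salez \cite[Proposition 3]{HKS}, who build on Alon and Kozma
\cite{AK}. Alon then estimates Rayleigh quotients for the new graph on Specht
modules.

We replace all of these steps by the direct argument of
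\S\S\ref{s:swap}--\ref{s:sum}. It needs no octopus inequality, no heat-kernel
graph, no iteration and no representation theory. Its only use of the many-particle
structure is to expand the square of a sum of swap operators.

The plan of comparing Dirichlet forms with the complete graph goes back to
Diaconis and Saloff-Coste \cite{DSC}. The form of our comparison,
Proposition~\ref{p:comp}, was conjectured for the interchange process by Hermon
and Salez \cite{HS}. For exclusion it can also be deduced, with another constant,
from \cite[Theorem 1.7]{Alon}, so our contribution there is the proof. The
three-site relation \eqref{e:alt} is classical, and is used in sum-of-squares
bounds for Quantum Max Cut, for example in \cite{TRZ}. The spectrum on the
complete graph is due to Diaconis and Shahshahani \cite{DS}. We rederive what we
need of it by the standard lifting argument, which also appears in \cite{HKS}.
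Negative dependence was used to bound $L_2$ distances by Salez \cite{Salez}, for
exclusion with reservoirs, and \S\ref{s:few} is in that spirit.

\subsection{On the interchange process and Aldous' conjecture}

Proposition~\ref{p:comp} shows that the spectral-gap of $\EX(k)$ is at least
$\lambda/144$. This is an elementary weak form of the theorem of \cite{CLR}.
Relation \eqref{e:alt} fails for labelled particles. So, unlike the methods of
\cite{Alon,HP}, ours gives nothing for the interchange process.

\subsection*{Organization of the paper}

Notation and two standard computations are in \S\ref{s:prelim}. In \S\ref{s:comp}
we state the comparison with the complete graph and deduce Theorem~\ref{t:main}
from it. The comparison is motivated in \S\ref{s:overview} and proved in
\S\S\ref{s:swap}--\ref{s:sum}. Theorem~\ref{t:few} is proved in \S\ref{s:few}.

\section{Preliminaries}\label{s:prelim}

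Inner products and norms are taken with respect to counting measure, and
$\|\cdot\|$ is the Euclidean norm. For symmetric matrices, $M\preceq M'$ means
that $M'-M$ is positive semidefinite.

\subsection{Generators}

For an edge $e=\{x,y\}$ put $b_e:=\one_x-\one_y\in\R^V$, in either orientation.
The generator of one walk is $-L$, where
\[
L:=\sum_{e\in E}r_e\,b_eb_e^{\mathsf T}.
\]
The kernel of $L$ consists of the constants, and its least positive eigenvalue is
$\lambda$.

Let $\Omega_k$ be the set of $k$-element subsets of $V$, and let $\pi$ be the
uniform distribution on it. For $f\in\R^{\Omega_k}$ put
$\tau_{xy}f(A):=f(A^{xy})$, where $A^{xy}$ is the image of $A$ under the
transposition of $x$ and $y$, and $\tau_{xx}:=I$. The operator
$\nabla_{xy}:=I-\tau_{xy}$ is symmetric and satisfies
$\nabla_{xy}^2=2\nabla_{xy}$. Define
\[
H:=\sum_{e=\{x,y\}\in E}r_e\nabla_{xy},\qquad
\bar H=\bar H_k:=\frac1n\sum_{\{x,y\}\subseteq V}\nabla_{xy}.
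\]
Then $-H$ generates $\EX(k)$ on $G$, and $-\bar H$ generates it on the complete
graph with rates $1/n$. Conjugation by a permutation of $V$ permutes the
transpositions, so $\bar H$ commutes with every permutation of $V$. Hence
$\bar H$ commutes with $H$, and the diagonal entries of $e^{-s\bar H}$ are all
equal.

\subsection{The complete graph}

Put $\theta_j:=j(n-j+1)/n$. For $0\le j\le n/2$ these numbers are distinct, and
$\theta_j\ge j/2$.

\begin{lemma}\label{l:BL}
For $0\le k\le n/2$, every eigenvalue of $\bar H_k$ is one of
$\theta_0,\dots,\theta_k$, and $\theta_j$ has multiplicity at most $\binom nj$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$ define
$U_k:\R^{\Omega_{k-1}}\to\R^{\Omega_k}$ by
$U_kg(A):=\sum_{x\in A}g(A\setminus\{x\})$. Its adjoint is
$U_k^*f(B)=\sum_{y\notin B}f(B\cup\{y\})$, so
$U_kU_k^*f(A)=kf(A)+\sum_{x\in A,\,y\notin A}f(A^{xy})$. Also $U_k$ commutes with
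permutations of $V$. These two facts give
\begin{equation}\label{e:updown}
U_kU_k^*=n(\theta_kI-\bar H_k),\qquad \bar H_kU_k=U_k\bar H_{k-1}.
\end{equation}
Now $\R^{\Omega_k}=\operatorname{Im}U_k\oplus\ker U_k^*$. On the first summand,
the eigenvalues of $\bar H_k$, counted with multiplicity, are among those of
$\bar H_{k-1}$. On the second, which has dimension at most $\binom nk$, we have
$\bar H_k=\theta_kI$. The lemma follows by induction.
\end{proof}

\subsection{Mixing times of independent particles}

Let $d_m(t)$ be the worst-case total-variation distance of $\RW(m)$ from
equilibrium. Take $\phi$ with $L\phi=\lambda\phi$ and $\phi(x)=\max|\phi|=1$ for
some $x$. Then
\begin{equation}\label{e:lower}
d_m(t)\ge d_1(t)\ge\tfrac12e^{-\lambda t},\qquad d_m(t)\ge1-8e^{2\lambda t}/m .
\end{equation}
The first bound follows from $e^{-\lambda t}=\sum_y(P_t(x,y)-1/n)\phi(y)$. For the
second, start all the walks at $x$ and sum $\phi$ over their positions. This sum
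has mean $me^{-\lambda t}$ at time $t$ and mean $0$ at equilibrium, with variance
at most $m$ in both cases. Apply Chebyshev's inequality at the midpoint of the
two means.

Now let $m=\lceil\sqrt n\rceil$ and $z:=\exp(\lambda\,\mix{\RW(m)}(\eps))$. By
\eqref{e:lower}, $1/\eps\le2z$ and $m(1-\eps)\le8z^2$. If $\eps\le1/4$, then
$z\ge2$, so $1/\eps\le z^2$ and $m\le z^6$. If $1/4<\eps\le1-8n^{-1/4}$, then
$1/\eps\le n^{1/4}\le z^2$. In both cases $n/\eps\le z^{14}$, that is,
\begin{equation}\label{e:sqrt}
\rel\log(n/\eps)\le14\,\mix{\RW(\lceil\sqrt n\rceil)}(\eps)
\qquad\text{for }\eps\le\max\{1/4,\,1-8n^{-1/4}\}.
\end{equation}

\section{Comparison with the complete graph}\label{s:comp}

\subsection{Statement of the comparison}

\begin{proposition}\label{p:comp}
For every connected graph, all rates and all $k$, we have
$H\succeq\frac{\lambda}{144}\bar H$.
\end{proposition}

Since $H$ and $\bar H$ commute,
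$e^{-tH}=e^{-t(H-\lambda\bar H/144)}\,e^{-\lambda t\bar H/144}$. By the
proposition, the first factor is a contraction. Thus for all
$g\in\R^{\Omega_k}$, by the Cauchy--Schwarz inequality,
\begin{equation}\label{e:contract}
\|e^{-tH}g\|_1^2\le\binom nk\|e^{-tH}g\|^2\le\binom nk\|e^{-s\bar H}g\|^2,
\qquad\text{where }s:=\frac{\lambda t}{144}.
\end{equation}

\subsection{Proof of Theorem~\ref{t:main} (general mixing bound)}

Start the process at $A$ and put $g:=\one_A-\pi$. The total-variation distance
from $\pi$ at time $t$ is $\frac12\|e^{-tH}g\|_1$. By \eqref{e:contract}, the
equality of the diagonal entries of $e^{-2s\bar H}$, and Lemma~\ref{l:BL},
\[
\|e^{-tH}g\|_1^2\le\binom nk e^{-2s\bar H}(A,A)-1=\tr e^{-2s\bar H}-1
\le\sum_{j=1}^k\binom nje^{-js}\le\exp(ne^{-s})-1 .
\]
For $t=288\,\rel\log(n/\eps)$ we have $ne^{-s}\le\eps^2$, so the right side is at
most $2\eps^2$. This proves \eqref{e:main}. The second assertion follows from
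\eqref{e:sqrt}. \qed

\section{An overview of our approach}\label{s:overview}

It remains to prove Proposition~\ref{p:comp}. Fix $f\in\R^{\Omega_k}$, and define
the \emph{swap energy} of two vertices by
\[
D(x,y):=\langle f,\nabla_{xy}f\rangle=\tfrac12\|\nabla_{xy}f\|^2 .
\]
This is a symmetric $n\times n$ matrix with nonnegative entries and zero
diagonal. The two quantities to be compared are
\[
\cE:=\langle f,Hf\rangle=\sum_{e=\{x,y\}\in E}r_eD(x,y),\qquad
\bar\cE:=\langle f,\bar Hf\rangle=\frac1{2n}\sum_{x,y\in V}D(x,y).
\]
Let $\Pi:=I-\frac1n\one\one^{\mathsf T}$ be the projection onto the vectors in
$\R^V$ with sum zero. Since $D$ has zero diagonal, for every real $\gamma$,
\begin{equation}\label{e:trace}
\tfrac12\tr\big(D(L-\gamma\Pi)\big)=\gamma\bar\cE-\cE .
\end{equation}

Suppose for a moment that $v^{\mathsf T}Dv\le0$ for all $v$ with sum zero, as is
the case for squared Euclidean distances. As $L-\lambda\Pi\succeq0$, identity
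\eqref{e:trace} would give $\cE\ge\lambda\bar\cE$ at once.

Swap energies have this property up to an error, which may be measured from any
vertex we choose (Lemma~\ref{l:three}). We shall write $L-\gamma\Pi$ as
$\sum_er_ev_ev_e^{\mathsf T}$, where $v_e$ is a small perturbation of $b_e$, and
measure the error for $v_e$ from an endpoint of $e$. The vectors $b_e$ then
contribute $O(\cE)$, and the perturbations contribute
$O(\gamma^2\bar\cE/\lambda)$ (Lemma~\ref{l:rank}). The gain in \eqref{e:trace} is
linear in $\gamma$ and the loss is quadratic, so it suffices to take $\gamma$ to
be a small multiple of $\lambda$.

\section{Results to control swap energies}\label{s:swap}

\subsection{Three sites}

\begin{lemma}\label{l:three}
Let $x\in V$.
\begin{enumerate}
\item[(i)] If $v\in\R^V$ has sum zero, then
$\frac12v^{\mathsf T}Dv\le\sum_wv(w)^2D(x,w)$.
\item[(ii)] For all $y,z\in V$, we have $D(y,z)\le3\big(D(x,y)+D(x,z)\big)$.
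\end{enumerate}
\end{lemma}

\begin{proof}
For distinct $x,y,z$ we have
\begin{equation}\label{e:alt}
I-\tau_{xy}-\tau_{xz}-\tau_{yz}+\tau_{xy}\tau_{xz}+\tau_{xz}\tau_{xy}=0 .
\end{equation}
Indeed, applied to a function $h$ at a set $A$, the left side gives
$\sum_\sigma\operatorname{sgn}(\sigma)h(\sigma A)$, the sum being over the six
permutations of $\{x,y,z\}$. Two of the three sites are both in $A$ or both
outside $A$. Their transposition $\rho$ fixes $A$, so the terms $\sigma$ and
$\sigma\rho$ cancel.

Substituting $\tau=I-\nabla$ turns \eqref{e:alt} into
$\nabla_{xy}\nabla_{xz}+\nabla_{xz}\nabla_{xy}=\nabla_{xy}+\nabla_{xz}-\nabla_{yz}$.
Hence
\begin{equation}\label{e:gram}
2\langle\nabla_{xy}f,\nabla_{xz}f\rangle
=D(x,y)+D(x,z)-D(y,z)+2\cdot\one_{\{y=z\}}D(x,y).
\end{equation}
This holds for all $x,y,z$: both sides vanish if $x\in\{y,z\}$, and both equal
$4D(x,y)$ if $y=z$.

For (i), multiply \eqref{e:gram} by $v(y)v(z)$ and sum over $y$ and $z$. The first
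two terms on the right disappear because $v$ has sum zero, leaving
\[
0\le2\Big\|\sum_wv(w)\nabla_{xw}f\Big\|^2
=-v^{\mathsf T}Dv+2\sum_wv(w)^2D(x,w).
\]
For (ii) we may assume $y\ne z$. Then use \eqref{e:gram} and
\[
-2\langle\nabla_{xy}f,\nabla_{xz}f\rangle\le\|\nabla_{xy}f\|^2+\|\nabla_{xz}f\|^2
=2D(x,y)+2D(x,z).\qedhere
\]
\end{proof}

\subsection{A rank bound}

The next lemma concerns only the graph.

\begin{lemma}\label{l:rank}
Let $R$ be a symmetric matrix with $RLR\preceq\kappa I$, and put $u_e:=Rb_e$. For
every $a:V\to[0,\infty)$,
\[
\sum_{e\in E}r_e\sum_{w\in V}u_e(w)^2\Big(a(w)+\min_{x\in e}a(x)\Big)
\le2\kappa\sum_{w\in V}a(w).
\]
\end{lemma}

\begin{proof}
We have $\sum_er_eu_eu_e^{\mathsf T}=RLR\preceq\kappa I$. Its diagonal entries
give $\sum_er_eu_e(w)^2\le\kappa$, so the terms with $a(w)$ contribute at most
$\kappa\sum_wa(w)$.

For $S\subseteq V$, the matrix $\sum_{e\subseteq S}r_eu_eu_e^{\mathsf T}$ is also
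$\preceq\kappa I$. It has rank at most $|S|$, since the vectors $b_e$ with
$e\subseteq S$ are supported on $S$. Taking its trace gives
$\sum_{e\subseteq S}r_e\|u_e\|^2\le\kappa|S|$. Apply this to $S=\{w:a(w)>h\}$ and
integrate over $h\in(0,\infty)$ to get
$\sum_er_e\|u_e\|^2\min_{x\in e}a(x)\le\kappa\sum_wa(w)$.
\end{proof}

\section{Summing over the edges: proof of Proposition~\ref{p:comp}}\label{s:sum}

Put $\gamma:=\lambda/24$. Let $R$ be the symmetric matrix that kills the constants
and multiplies each eigenvector of $L$ with eigenvalue $\mu\ge\lambda$ by
$1-\sqrt{1-\gamma/\mu}$. This factor lies in $[0,\gamma/\mu]$. Checking on
eigenvectors, we find
\begin{equation}\label{e:R}
(I-R)L(I-R)=L-\gamma\Pi,\qquad RLR\preceq\frac{\gamma^2}{\lambda}I,\qquad
0\preceq R\preceq I .
\end{equation}
Put $u_e:=Rb_e$ and $v_e:=b_e-u_e$. Each $v_e$ has sum zero. By \eqref{e:R},
$\|v_e\|^2\le\|b_e\|^2=2$ and $\sum_er_ev_ev_e^{\mathsf T}=L-\gamma\Pi$.

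The rows of $D$ have average sum $2\bar\cE$. Choose a vertex $o$ for which
$a(w):=D(o,w)$ satisfies $\sum_wa(w)\le2\bar\cE$. Name the endpoints of each edge
$e$ as $x_e,y_e$, so that $a(x_e)\le a(y_e)$.

Apply Lemma~\ref{l:three}(i) with $v=v_e$ and $x=x_e$. On the right side, the term
$w=x_e$ vanishes, and the term $w=y_e$ is at most $2D(x_e,y_e)$. For every other
$w$ we have $v_e(w)=-u_e(w)$, and $D(x_e,w)\le3(a(w)+a(x_e))$ by
Lemma~\ref{l:three}(ii). Thus
\[
\tfrac12v_e^{\mathsf T}Dv_e\le2D(x_e,y_e)+3\sum_wu_e(w)^2\big(a(w)+a(x_e)\big).
\]
Multiply by $r_e$ and sum over the edges. Using \eqref{e:trace} on the left and
Lemma~\ref{l:rank} with $\kappa=\gamma^2/\lambda$ on the right, we obtain
\[
\gamma\bar\cE-\cE\le2\cE+\frac{6\gamma^2}{\lambda}\sum_wa(w)
\le2\cE+\frac{12\gamma^2}{\lambda}\bar\cE=2\cE+\frac\gamma2\bar\cE .
\]
Therefore $\cE\ge\gamma\bar\cE/6=\lambda\bar\cE/144$. As $f$ was arbitrary, this
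proves Proposition~\ref{p:comp}, and with it Theorem~\ref{t:main}. \qed

\section{Mixing for a given number of particles: proof of
Theorem~\ref{t:few}}\label{s:few}

We use Liggett's inequality (see \cite[Chapter VIII]{Liggett}; it is also a
special case of the negative association proved in \cite{BBL}). It states that if
$A_0$ is deterministic, then
\begin{equation}\label{e:lig}
\mathrm P[B\subseteq A_t]\le\prod_{y\in B}\mathrm P[y\in A_t]
\qquad\text{for all }B\subseteq V\text{ and }t\ge0 .
\end{equation}
It will show that, once a single walk has mixed, most of the law of $A_t$
satisfies the hypothesis of the next lemma.

\subsection{Measures that are spread out}

Let $Q_j$ be the orthogonal projection onto the $\theta_j$-eigenspace of $\bar H$,
for any number of particles from $j$ to $k$. For a measure $\nu$ on $\Omega_k$ and
$B\in\Omega_j$, put $\nu_j(B):=\sum_{A\supseteq B}\nu(A)$.

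\begin{lemma}\label{l:spread}
Let $1\le j\le k\le n/2$. If $\nu$ has total mass at most $1$ and
$\max_B\nu_j(B)\le(2k/n)^j$, then $\binom nk\|Q_j\nu\|^2\le(4k)^j/j!$.
\end{lemma}

\begin{proof}
Let $j<i\le k$. We have $U_i^*\nu_i=(k-i+1)\nu_{i-1}$. By \eqref{e:updown},
$U_i^*Q_j=Q_jU_i^*$, and $U_iU_i^*$ acts on the range of $Q_j$ as multiplication
by $n(\theta_i-\theta_j)=(i-j)(n-i-j+1)$. Hence
\[
(k-i+1)^2\|Q_j\nu_{i-1}\|^2=(i-j)(n-i-j+1)\|Q_j\nu_i\|^2 .
\]
Chaining these identities for $i=j+1,\dots,k$, and using $\nu_k=\nu$, gives
\[
\binom{n-2j}{k-j}\|Q_j\nu\|^2=\|Q_j\nu_j\|^2
\le\max_B\nu_j(B)\sum_B\nu_j(B)\le\Big(\frac{2k}n\Big)^j\binom kj .
\]
Finally, since $n-2i\le2(n-k-i)$,
\[
\binom nk\binom kj\Big/\binom{n-2j}{k-j}
=\frac1{j!}\prod_{i=0}^{j-1}\frac{(n-2i)(n-2i-1)}{n-k-i}\le\frac{(2n)^j}{j!}.
\qedhere
\]
\end{proof}

\subsection{Proof of \eqref{e:few}}

The right side of \eqref{e:few} increases with $k$, so we may take $k\le n/2$. Fix
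$A_0$ and let $t_0:=\mix{\RW(1)}(\eps/(4k))$. Put
\[
q(y):=\mathrm P[y\in A_{t_0}]=\sum_{x\in A_0}P_{t_0}(x,y),\qquad
W:=\{y:q(y)\le2k/n\}.
\]
Then
\[
\delta:=\mathrm P[A_{t_0}\not\subseteq W]\le\sum_{y\notin W}q(y)
\le2\sum_y\big(q(y)-k/n\big)_+\le2k\,d_1(t_0)\le\eps/2 .
\]
Write the law of $A_{t_0}$ as $\nu+\nu'$, where $\nu$ is its restriction to
subsets of $W$ and $\nu'$ has mass $\delta$. If $B\not\subseteq W$ then
$\nu_j(B)=0$, and otherwise $\nu_j(B)\le(2k/n)^j$ by \eqref{e:lig}. So
Lemma~\ref{l:spread} applies for every $1\le j\le k$.

Let $g:=\nu-(1-\delta)\pi=\sum_{j=1}^kQ_j\nu$ and
$t:=144\,\rel\log(8k/\eps^2)$. By \eqref{e:contract} and $\theta_j\ge j/2$,
\[
\|e^{-tH}g\|_1^2\le\sum_{j\ge1}e^{-js}\frac{(4k)^j}{j!}
=e^{\eps^2/2}-1\le\eps^2 .
\]
The law of $A_{t_0+t}$ differs from $\pi$ by $e^{-tH}g+(e^{-tH}\nu'-\delta\pi)$.
Its total-variation distance from $\pi$ is therefore at most
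$\eps/2+\delta\le\eps$. \qed

\subsection{Comparison with independent particles}

By \eqref{e:lower}, $\mix{\RW(1)}(\eps/(4k))\ge\rel\log(2k/\eps)$. Also
$\log(8k/\eps^2)\le3\log(2k/\eps)$. So \eqref{e:few} gives
\begin{equation}\label{e:433}
\mix{\EX(k)}(\eps)\le433\,\mix{\RW(1)}\!\left(\tfrac{\eps}{4k}\right).
\end{equation}

To finish we use a standard separation argument. Let $\bar d_k(t)$ be the largest
total-variation distance between the laws of $\RW(k)$ at time $t$ from two
starting states. Then $d_k\le\bar d_k\le2d_k$, and $\bar d_k$ is
submultiplicative. By reversibility, each transition probability at time $2t$ is
at least $(1-\bar d_k(t))^2$ times its stationary value \cite[Chapter 4]{AF}.

Let $\eps\le1/4$ and $T:=\mix{\RW(k)}(\eps)$. Then
$\bar d_k(6T)\le(2\eps)^6\le\eps/16$, and so
$\big(n\min_{x,y}P_{12T}(x,y)\big)^k\ge(1-\eps/16)^2$. It follows that
\[
d_1(12T)\le1-n\min_{x,y}P_{12T}(x,y)\le-\frac2k\log\Big(1-\frac{\eps}{16}\Big)
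\le\frac{\eps}{4k}.
\]
With \eqref{e:433}, this proves \eqref{e:conj} with $C=12\cdot433$, and completes
the proof of Theorem~\ref{t:few}. \qed

\begin{remark}\label{r:sp}
Let $t_{\mathrm{sp}}(\eta)$ be the spectral-profile bound of \cite{GMT}, so that
$\max_{x,y}|nP_t(x,y)-1|\le\eta$ at time $t=t_{\mathrm{sp}}(\eta)$. For $k\ge2$
and $\eta=\eps/k$ we get $\bar d_1(3t)\le\eta^3\le\eps/(4k)$. Hence \eqref{e:433}
yields $\mix{\EX(k)}(\eps)\le1299\,t_{\mathrm{sp}}(\eps/k)$, and the case $k=1$
is immediate. This is the bound of \cite[Theorem 1.2]{HP}, without the
assumptions that $G$ is regular and that $k$ is at most a fixed power of $n$
below one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AF} D. Aldous and J. Fill.
\emph{Reversible Markov chains and random walks on graphs}.
Unfinished monograph, 2002.

\bibitem{Alon} G. Alon.
Spectral comparison on Specht modules and mixing of the interchange process.
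arXiv:2610.22151, 2026.

\bibitem{AK} G. Alon and G. Kozma.
Comparing with octopi.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020. arXiv:1811.10537.

\bibitem{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett.
Negative dependence and the geometry of polynomials.
\emph{J. Amer. Math. Soc.} 22:521--567, 2009.

\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer.
Proof of Aldous' spectral gap conjecture.
\emph{J. Amer. Math. Soc.} 23:831--851, 2010.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste.
Comparison theorems for reversible Markov chains.
\emph{Ann. Appl. Probab.} 3:696--730, 1993.

\bibitem{DS} P. Diaconis and M. Shahshahani.
Time to reach stationarity in the Bernoulli--Laplace diffusion model.
\emph{SIAM J. Math. Anal.} 18:208--218, 1987.

\bibitem{GMT} S. Goel, R. Montenegro and P. Tetali.
Mixing time bounds via the spectral profile.
\emph{Electron. J. Probab.} 11:1--26, 2006.

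\bibitem{HKS} J. Hermon, G. Kozma and J. Salez.
Universality of cutoff for the exclusion process.
arXiv:2609.31187, 2026.

\bibitem{HP} J. Hermon and R. Pymar.
The exclusion process mixes (almost) faster than independent particles.
\emph{Ann. Probab.} 48:3077--3123, 2020. arXiv:1808.10846.

\bibitem{HP2} J. Hermon and R. Pymar.
A direct comparison between the mixing time of the interchange process with
``few'' particles and independent random walks. arXiv:2105.13486, 2021.

\bibitem{HS} J. Hermon and J. Salez.
The interchange process on high-dimensional products.
\emph{Ann. Appl. Probab.} 31, 2021.

\bibitem{Liggett} T. M. Liggett.
\emph{Interacting particle systems}. Springer, 1985.

\bibitem{Morris} B. Morris.
The mixing time for simple exclusion.
\emph{Ann. Appl. Probab.} 16:615--635, 2006.

\bibitem{Oliveira} R. I. Oliveira.
Mixing of the symmetric exclusion processes in terms of the corresponding
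single-particle random walk. \emph{Ann. Probab.} 41:871--913, 2013.

\bibitem{Salez} J. Salez.
Universality of cutoff for exclusion with reservoirs.
\emph{Ann. Probab.} 51, 2023.

\bibitem{TRZ} J. Takahashi, C. Rayudu, C. Zhou, R. King, K. Thompson and O. Parekh.
An SU(2)-symmetric semidefinite programming hierarchy for Quantum Max Cut.
arXiv:2307.15688, 2023.

\end{thebibliography}
\end{document}
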